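\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}\nc{\sssec}{\subsubsection}\nc{\on}{\operatorname}
\nc{\ol}{\overline}\nc{\wh}{\widehat}\nc{\wt}{\widetilde}
\nc{\BC}{\mathbb C}\nc{\BD}{\mathbb D}\nc{\BF}{\mathbb F}\nc{\BG}{\mathbb G}
\nc{\BL}{\mathbb L}\nc{\BQ}{\mathbb Q}\nc{\BS}{\mathbb S}\nc{\BZ}{\mathbb Z}
\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}\nc{\CL}{\mathcal L}\nc{\CO}{\mathcal O}
\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}\nc{\CV}{\mathcal V}\nc{\CY}{\mathcal Y}
\nc{\CZ}{\mathcal Z}\nc{\CM}{\mathcal M}
\nc{\bB}{\mathbf B}\nc{\bC}{\mathbf C}\nc{\bD}{\mathbf D}\nc{\bO}{\mathbf O}
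\nc{\fh}{\mathfrak h}\nc{\fp}{\mathfrak p}\nc{\fq}{\mathfrak q}\nc{\fs}{\mathfrak s}
\nc{\fu}{\mathfrak u}\nc{\fv}{\mathfrak v}
\nc{\sB}{\mathsf B}\nc{\sP}{\mathsf P}\nc{\sT}{\mathsf T}\nc{\sW}{\mathsf W}\nc{\sff}{\mathsf f}
\nc{\cG}{{\check G}}\nc{\cM}{{\check M}}\nc{\cg}{{\check{\mathfrak g}}}
\nc{\tH}{\wt H}\nc{\tZ}{\wt Z}
\nc{\Bun}{\on{Bun}}\nc{\Shv}{\on{Shv}}\nc{\Nilp}{{\on{Nilp}}}\nc{\LS}{\on{LS}}
\nc{\IndCoh}{\on{IndCoh}}\nc{\QCoh}{\on{QCoh}}\nc{\Frob}{\on{Frob}}
\nc{\Tr}{\on{Tr}}\nc{\tr}{\on{tr}}\nc{\Hom}{\on{Hom}}\nc{\Aut}{\on{Aut}}
\nc{\Sym}{\on{Sym}}\nc{\Exc}{\on{Exc}}\nc{\Eis}{\on{Eis}}\nc{\CT}{\on{CT}}
\nc{\Poinc}{\on{Poinc}}\nc{\poinc}{\mathsf{poinc}}\nc{\AS}{\on{AS}}\nc{\pt}{\on{pt}}

\begin{document}

\title[The Poincar\'e function and the Plancherel formula]{The Poincar\'e function and the Plancherel formula\\ for unramified automorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

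\begin{abstract}
Gaitsgory, Lafforgue and Raskin proved that the unramified Langlands isomorphism over a function field takes the vacuum Poincar\'e function to the unit of the excursion algebra. We strengthen this to a Plancherel theorem. For a split reductive group, under the restrictions on the characteristic required by geometric Langlands theory, we identify $L^2(\Bun_G(\BF_q))$ isometrically with an $L^2$-space on the set of all Arthur parameters. The measure is given explicitly by adjoint $L$-values, and the Poincar\'e function becomes the indicator function of the tempered parameters.

\medskip

In particular, the Lapid--Mao formula holds for everywhere unramified generic cusp forms on split semi-simple groups of any type.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\ssec{What is the question?}

\sssec{}
Let $X_0$ be a smooth projective geometrically connected curve over $\BF_q$, let $X$ be its base change to $\ol\BF_q$, and let $G$ be a split connected reductive group. The characteristic is restricted as in Sect.~\ref{ss:conv}. We fix an isomorphism $\ol\BQ_\ell\simeq\BC$ and put
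$$V:=\mathsf{Funct}_c(\Bun_G(\BF_q),\BC),\qquad (v,w):=\sum_b\frac{v(b)\ol{w(b)}}{|\Aut(b)|}.$$

Let $\LS$ be the stack of $\cG$-local systems on $X$ with restricted variation. The geometric Langlands equivalence gives
$$V\simeq\Tr(\Frob,\IndCoh_\Nilp(\LS)).$$
Hence $V$ is a module over the excursion algebra $\Exc=\Tr(\Frob,\QCoh(\LS))$. Moreover, each closed invariant subset $Y$ of the nilpotent cone of $\cg$ defines a submodule $V_Y$, the image of $\Tr(\Frob,\IndCoh_Y(\LS))$.

\sssec{}
The main theorem of \cite{GLR1} (Theorem 1.3.10 there) states that the vacuum Poincar\'e function $\poinc\in V$ is the image of $1$ under the map $\Exc\to V$ induced by $\QCoh\subset\IndCoh_\Nilp$. Thus $V_{\{0\}}=\Exc\cdot\poinc$.

This locates $\poinc$ as a vector. It is also a functional, since $(v,\poinc)$ is the basic Whittaker coefficient of $v$. To compute this functional one has to know the inner product on the spectral side. We determine the inner product on all of $V$.

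\ssec{What is proved here?}

\sssec{}
An \emph{Arthur parameter} is a triple $\psi=(\sigma,z,\phi)$, where:
\begin{itemize}
\item $\sigma$ is a semi-simple $\cG$-local system on $X$, with automorphism group $H_\sigma$;
\item $z$ is a Weil structure on $\sigma$ such that $(\sigma,z)$ is semi-simple and pure of weight $0$;
\item $\phi:SL_2\to H_\sigma$ is a homomorphism that commutes with $z$.
\end{itemize}
Write $\phi(t)$ for the image of $\on{diag}(t,t^{-1})$, and $e$ for the image of the raising operator. Put $z^\phi:=z\cdot\phi(q^{1/2})$. An element $a\in\Exc$ is a function on Weil local systems, and we set $a(\psi):=a(\sigma,z^\phi)$.

Let $\Psi$ be the set of isomorphism classes of Arthur parameters, and let $\Psi_Y$ be the subset where $e\in Y$. The points of $\Psi_{\{0\}}$ are the \emph{tempered} parameters.

\sssec{}
Only finitely many pairs $(\sigma,\phi)$ occur. For each of them, the possible $z$ form the set of conjugacy classes in a coset of a compact Lie group (Sect.~\ref{sss:K}). So $\Psi$ is compact. Let $dz$ be the measure on $\Psi$ induced by the invariant probability measures on these cosets.

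Decompose $\cg_\sigma=\bigoplus_{j\geq0}\cg_j\otimes\Sym^j(\BC^2)$ under $\phi$. The $\cg_j$ are Weil local systems by means of $z$. Put
$$L(\psi):=\prod_jL(1+\tfrac j2,\cg_j)=\prod_{i,j}\det\bigl(1-q^{-1-j/2}z\mid H^i(X,\cg_j)\bigr)^{(-1)^{i+1}}.$$
Let $L^\flat(\psi)$ be the same product without the factor $(i,j)=(2,0)$, the only one that can be infinite. It is a positive continuous function on $\Psi$.

Put $d_G:=\dim\Bun_G$ and $d_N:=\dim\Bun_{N,\rho(\omega_X)}$, and define
\begin{equation}\label{e:mu}
d\mu:=q^{\,d_N-d_G+\frac12\dim(H_\sigma\cdot e)}\,\frac{dz}{L^\flat(\psi)}.
\end{equation}

\sssec{}
In Sect.~\ref{s:transform} we define a line bundle $\CS$ on $\Psi$ with structure group $\{\pm1\}$, trivialized over $\Psi_{\{0\}}$. We also define a linear map $v\mapsto\wh v$ from $V$ to continuous sections of $\CS$. This map is an explicit Chern character on the spectral side, and its definition does not involve the inner product.

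\begin{thm}\label{t:main}\hfill
\begin{enumerate}
\item[(a)] For $a\in\Exc$ we have $\wh{av}(\psi)=a(\psi)\wh v(\psi)$.
\item[(b)] The section $\wh\poinc$ equals $1$ on $\Psi_{\{0\}}$ and $0$ elsewhere.
\item[(c)] An element $v$ lies in $V_Y$ if and only if $\wh v$ vanishes outside $\Psi_Y$.
\item[(d)] The map $v\mapsto\wh v$ extends to a unitary isomorphism
$$L^2(\Bun_G(\BF_q))\overset\sim\longrightarrow L^2(\Psi,\mu;\CS).$$
It takes the closure of $V_Y$ onto $L^2(\Psi_Y,\mu;\CS)$.
\end{enumerate}
\end{thm}

Point (b) restates the theorem of \cite{GLR1}, which we use. The main assertion is (d).

\sssec{}
The first consequence is the spectral expansion of the Whittaker functional.

\begin{cor}\label{c:LM}\hfill
\begin{enumerate}
\item[(a)] For $v\in V$ and $a\in\Exc$,
$$(v,\poinc)=\int_{\Psi_{\{0\}}}\wh v\,d\mu,\qquad \|a\cdot\poinc\|^2=\int_{\Psi_{\{0\}}}|a|^2\,d\mu.$$
\item[(b)] Let $G$ be semi-simple and let $(\sigma,z)$ be an irreducible Weil $\cG$-local system. The corresponding eigenspace of $\Exc$ in $L^2(\Bun_G(\BF_q))$ is a line, spanned by a cusp form $f$, and
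$$\frac{|(f,\poinc)|^2}{(f,f)}=\frac{q^{\,d_N-d_G}}{|\Aut(\sigma,z)|\cdot L(1,\cg_{\sigma,z})}.$$
\end{enumerate}
\end{cor}

Point (b) is the everywhere unramified function field case of the formula conjectured by Lapid and Mao \cite{LM}, written for the counting measures. The geometric local system $\sigma$ is allowed to be reducible.

\begin{rem}
As a check, take $X_0=\mathbb P^1$ and $G=SL_2$, so that $d_N-d_G=4$. Point (a) gives
$$\|\poinc\|^2=q^4\int_{SO(3)}\det(1-q^{-1}z\mid\mathfrak{sl}_2)\,dz=q^4-q.$$
On the other hand, $\poinc$ is supported on $\CO^{2}$ and $\CO(1)\oplus\CO(-1)$, and its absolute value at each is the order of the automorphism group. This gives $(q^3-q)+(q-1)q^3$, the same number.
\end{rem}

\sssec{}
The second consequence concerns Conjectures 3.1.7, 3.3.2, 3.3.3 and 3.3.9 of \cite{GLR1}. For a nilpotent orbit $\bO$, let $L^2_\bO$ be the subspace that corresponds to $\Psi_\bO$. Let $\mathsf R_{q,\bO}\subset\cG/\!/\cG$ be the image of the elements $\phi(q^{1/2})k$, where $\phi$ has type $\bO$ and $k$ is a compact element of its centralizer.

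\begin{cor}\label{c:Arthur}\hfill
\begin{enumerate}
\item[(a)] We have $L^2(\Bun_G(\BF_q))=\bigoplus_\bO L^2_\bO$. At every place $x$, the Hecke spectrum of $L^2_\bO$ lies in $\mathsf R_{q_x,\bO}$.
\item[(b)] The space $V_Y$ is dense in $\bigoplus_{\bO\subset Y}L^2_\bO$, and it is the intersection of this sum with $V$.
\item[(c)] Let $G$ be semi-simple. The Hecke-finite part of $V_{\ol\bO}/V_{\ol\bO-\bO}$ maps isomorphically onto the discrete part of $L^2_\bO$.
\end{enumerate}
\end{cor}

\ssec{What was known before?}

\sssec{}
The subquotients of the filtration $V_Y$ are computed in \cite{GLR2}, where the Arthur--Ramanujan conjecture for unramified cusp forms is deduced. That argument does not go through the residual spectrum.

The closest earlier work is \cite{OpR}. For semi-simple $G$ it shows that the bilinear matrix coefficients of Hecke operators are moments of complex measures on $\bigcup_\bO\mathsf R_{q_x,\bO}$, whose supports detect $V_Y$. It deduces that the filtration is rational. Positivity of these measures is not asserted there. For semi-simple $G$, points (a) and (b) of Corollary~\ref{c:Arthur} can also be derived from this criterion by the spectral theorem, and we do not claim them as new in that case.

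The part of the spectrum that comes from unramified Borel Eisenstein series was treated by Kazhdan and Okounkov \cite{KO}. For $PGL_n$, Corollary~\ref{c:LM}(b) follows from the Rankin--Selberg method (cf.\ \cite{LM}). Values of the shape $L(\psi)$ appear in the period conjectures of \cite{BZSV}.

\sssec{}
The material up to Sect.~\ref{ss:loc} reworks known ideas. We include proofs because we need exact normalizations.
\begin{itemize}
\item The quadratic model of $\LS$ is taken from \cite{OpR}, and goes back to Goldman--Millson and Pridham.
\item Clifford modules along a nilpotent orbit are used in \cite{GLR2} and \cite{OpR}, following V.~Lafforgue and Ben-Zvi--Raskin--Venkatesh.
\item The weight argument for categorical traces is that of \cite{GaLiRe} and \cite{OpR}.
\item Expanding a pairing by local cohomology along nilpotent orbits is the method of \cite{KO}. It is applied to the present categories in \cite{OpR}.
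\end{itemize}

\ssec{How does the proof go?}

After the recollections in Sect.~\ref{s:rec}, we construct the transform in Sect.~\ref{s:transform} and prove points (a)--(c). Point (d) needs three further steps.

In Sect.~\ref{s:bilinear} we show that the automorphic duality is Serre duality, up to one line bundle on each component of $\LS$. This gives a bilinear formula whose density has absolute value \eqref{e:mu}, up to one constant for each $\sigma$.

In Sect.~\ref{s:herm} we use purity to compute the Hermitian adjoints of excursion operators. Positivity of the inner product then removes all phases.

In Sect.~\ref{s:whit} we find the constants by comparing the $!$- and $*$-Whittaker functionals. In characteristic $0$, without Frobenius, the two functionals are compared in \cite{FR} (using \cite{Lin}) and in \cite{NT}. We argue differently, by reduction to irreducible local systems.

The corollaries are proved in Sect.~\ref{s:cor}, and the quadratic model in the appendix.

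\ssec{Conventions}\label{ss:conv}

We assume the conditions on the characteristic from \cite[Sects. 14.4.1 and D.1.1]{AGKRRV1} for $G$, its Levi subgroups and their derived groups. They hold when the characteristic is large in terms of the root datum.

Frobenius acts on everything by transport of structure along the geometric Frobenius element. A \emph{Weil object} is an object with an isomorphism to its transport. We write $\Tr$ for categorical traces, and $\tr$ for alternating traces on complexes and on $\BZ/2$-graded spaces. The trace function of a constructible Weil complex $\CF$ is denoted $\sff(\CF)$.

\section{Recollections and a local model}\label{s:rec}

\ssec{The results that we use}

\sssec{}
Put $\bC:=\Shv_\Nilp(\Bun_G)$. Consider the usual maps
$$\Bun_G\overset{\fp}\longleftarrow\Bun_{N,\rho(\omega_X)}\overset\chi\longrightarrow\BG_a.$$
Let $\AS$ be the Artin--Schreier sheaf, and put $\Poinc:=\fp_!\chi^*\AS$, so that $\poinc=\sff(\Poinc)$. We use the following results.

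\medskip

\noindent(R1) \cite[Theorems 1.1.7 and 1.3.9]{GR}, completed by \cite{OpGL}; see also \cite[Sects. 1.3 and 1.5]{GLR1}. There is a Frobenius-equivariant $\QCoh(\LS)$-linear equivalence $\BL:\bC\to\IndCoh_\Nilp(\LS)$. Hecke functors correspond to tensoring with evaluation bundles. The embedding $\bC\to\Shv(\Bun_G)$ preserves compactness, and its right adjoint is the Beilinson projector $\sP$. The functor $\Hom(\Poinc,-)$ corresponds to global sections. We have $\BL(\sP(\Poinc))=\Xi(\CO)$, where $\Xi$ is the embedding of $\QCoh$ into $\IndCoh$.

The components of $\LS$ are indexed by semi-simple local systems $\sigma$, and we write $\bC=\bigoplus_\sigma\bC_\sigma$.

\medskip

\noindent(R2) \cite[Theorem 5.2.3]{AGKRRV3}. We have $\Tr(\Frob,\bC)\simeq V$, and the class of a compact Weil object $\CF$ goes to $\sff(\CF)$. These classes span $V$, by \cite[Theorem 1.5.2]{GLR1} applied to delta-sheaves. Thus $V=\bigoplus V_\sigma$, where $\sigma$ runs over the finitely many Frobenius-stable classes.

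\medskip

\noindent(R3) \cite[Theorem 3.2.2]{AGKRRV2}. The pairing $\on C_c(\Bun_G,\CF_1\otimes\CF_2)$ identifies $\bC$ with its dual.

\medskip

\noindent(R4) \cite{GaLiRe}. Restriction identifies $\Exc$ with the product, over these $\sigma$, of the algebras of $H_\sigma$-invariant regular functions on the variety of Weil structures on $\sigma$. The algebra $\Exc$ is finite over each local Hecke algebra.

\medskip

\noindent(R5) \cite[Sects. 8 and 9]{GR}. The equivalence $\BL$ is compatible with the Eisenstein functors $\Eis_!$. In particular, they respect the decompositions by semi-simple local systems. For semi-simple $G$, the cone of $\fp_!\chi^*\AS\to\fp_*\chi^*\AS$ lies in the subcategory generated by Eisenstein series from proper parabolics.

\ssec{Weights}

\sssec{}
Fix a Frobenius-stable $\sigma$ and put $H:=H_\sigma$. This group is reductive, possibly disconnected. Let $\tH$ be the group of pairs consisting of an integer $m$, the \emph{degree}, and an isomorphism of $\sigma$ with its transport by $\Frob^m$. It is an extension of $\BZ$ by $H$. Its degree one part $\tH_1$ is the variety of Weil structures.

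\begin{lem}
There is a central element $c\in\tH$ of degree $n>0$ such that $(\sigma,c)$ is semi-simple and pure of weight $0$ over $\BF_{q^n}$.
\end{lem}

\begin{proof}
The monodromy group $\Gamma$ of $\sigma$ has semi-simple identity component \cite[1.3.9]{De}, so $\on{Out}(\Gamma)$ and $Z(\Gamma)$ are finite. Hence some element of positive degree has arithmetic monodromy contained in $\Gamma$. It commutes with $H$, and its conjugates differ from it by elements of $H\cap\Gamma=Z(\Gamma)$. So one of its powers is central. Purity follows from \cite[Th\'eor\`eme VII.6]{LLaf}, since all characters of $\Gamma$ have finite order.
\end{proof}

We freely replace $c$ by a power. For $z\in\tH_1$ we can write $z^n=ck$ with $k\in H$. This shows that $(\sigma,z)$ is semi-simple and pure of weight $0$ if and only if the image of $z$ in the reductive group $\tH/c^\BZ$ lies in a compact subgroup.

A representation of $\tH$ is \emph{pure of weight $r$} if all eigenvalues of $c$ on it have absolute value $q^{nr/2}$.

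\ssec{The quadratic model}

\sssec{}
Put
$$E:=H^1(X,\cg_\sigma),\qquad\fs:=H^2(X,\cg_\sigma)^*\simeq\fh(1),$$
where $\fh=\on{Lie}(H)$ and we use an invariant form on $\cg$. By \cite{De}, these are pure of weights $1$ and $-2$. Poincar\'e duality gives a symplectic form $\omega$ on $E$. The moment map $E\to\fs^*$ is $y\mapsto\frac12[y,y]$.

Let $R=\CO(E)\otimes\Sym(\fs[1])$ be the Koszul algebra of the moment map, and put $\CY:=\on{Spec}(R)/H$. Frobenius acts on $\CY$ through $\tH/H$. The \emph{null-cone} is the preimage of $0\in E/\!/H$.

\begin{prop}\label{p:model}
The component $\CZ\subset\LS$ containing $\sigma$ is Frobenius-equivariantly isomorphic to the completion of $\CY$ along the null-cone. Moreover:
\begin{enumerate}
\item[(a)] the singular support condition defined by $Y\subset\cg$ becomes the one defined by $Y\cap\fh\subset\fs$;
\item[(b)] if a vector bundle on $\CZ$ is equivariant for a power of Frobenius and has a pure fiber at $\sigma$, then it is equivariantly the pullback of this fiber from $\pt/H$.
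\end{enumerate}
\end{prop}

For semi-simple groups this model is constructed in \cite[Sect. 3]{OpR}. The argument is the same in general, and we give it in Appendix~\ref{s:app}.

\sssec{}
For a closed $\tH$-stable subset $Y$ of the nilpotent cone of $\fs$, put $\bB_Y:=\IndCoh_Y(\CY)$. The category $\IndCoh_Y(\CZ)$ consists of the objects of $\bB_Y$ supported on the null-cone.

The quotient is a module over $\QCoh((E/\!/H)-0)$. Since $E$ has weight $1$, Frobenius has no fixed points on $(E/\!/H)-0$. So the trace of Frobenius on the quotient is a module over the zero ring, and
\begin{equation}\label{e:big}
\Tr(\Frob,\IndCoh_Y(\CZ))\simeq\Tr(\Frob,\bB_Y).
\end{equation}
In particular, every compact Weil object of $\bB_\Nilp$ has a class in $V_\sigma$.

\section{Construction of the transform}\label{s:transform}

In this section we define $\wh v$ and prove points (a)--(c) of Theorem~\ref{t:main}.

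\ssec{Linear algebra at a nilpotent element}

\sssec{}\label{sss:K}
Let $e\in\fs$ be a nilpotent element whose $H$-orbit is $\tH$-stable. Choose a corresponding $\phi:SL_2\to H$, and let $Z\subset\tZ$ be its centralizers in $H\subset\tH$. Since $\phi$ is unique up to conjugacy, $\tZ$ surjects onto $\BZ$.

Let $K\subset\tZ_1$ be the preimage of a maximal compact subgroup of $\tZ/c^\BZ$. It is a coset of a maximal compact subgroup of $Z$. Its conjugacy classes form the part $\Psi_{\sigma,e}$ of $\Psi$ attached to $(\sigma,\phi)$.

For $z\in\tZ$ of degree $m$, put $z^\phi=z\phi(q^{m/2})$. This element fixes $e\in\fs$. \emph{From now on $\tZ$ acts through $z\mapsto z^\phi$.} We call a representation $W$ \emph{contracting} if $c^\phi$ acts locally finitely, with eigenvalues of absolute value $<1$. For finite-dimensional $W$ we write
$$\Delta(W):=\det(1-z^\phi\mid W).$$

\sssec{}
Let $E^e$ be the kernel of $e$ on $E$, and put $\fv:=\fs/[\fh,e]$. Let $\fu$ be the Lie algebra of the unipotent radical of the centralizer of $e$ in $H$. By Poincar\'e duality and the self-duality of $\cg_j$,
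$$\fv=\bigoplus_{j\geq0}H^0(X,\cg_j),\qquad(E^e)^*=\bigoplus_{j\geq0}H^1(X,\cg_j),\qquad\fu^*=\bigoplus_{j>0}H^2(X,\cg_j),$$
where $z^\phi$, for $z\in\tZ_1$, acts on each $j$-th summand as $q^{-1-j/2}z$. Hence these three spaces are contracting, and
\begin{equation}\label{e:L}
\frac1{L^\flat(\psi)}=\frac{\Delta(\fv)\,\Delta(\fu^*)}{\Delta((E^e)^*)}.
\end{equation}
For $z\in K$, purity and self-duality show that the eigenvalues on each summand are stable under complex conjugation. So each factor is positive.

\sssec{}
The quadratic form $Q(y)=\frac12\omega(ey,y)$ on $E$ has radical $E^e$. Let $E'\subset E$ be the image of the lowering operator. Then $E=E^e\oplus E'$, and $Q$ is non-degenerate and $\tZ$-invariant on $E'$.

\begin{lem}\label{l:spin}\hfill
\begin{enumerate}
\item[(a)] Each $H^1(X,\cg_j)$ has even dimension, and $\tZ$ acts on $E'$ through $SO(E')$.
\item[(b)] If a semi-simple $s\in Z$ commutes with $z\in\tZ_1$, then their lifts to $\on{Spin}(E')$ commute.
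\end{enumerate}
\end{lem}

\begin{proof}
Let $\CV$ be a self-dual, geometrically semi-simple Weil local system. Its Euler characteristic is even and $h^0=h^2$, so $h^1$ is even. By duality, $\epsilon(\CV):=\det(q^{-1/2}\Frob\mid H^1(X,\CV))$ equals $\pm1$.

Suppose that $\CV$ is symplectic. Then $\det\CV$ is trivial, and Frobenius has determinant $1$ on $H^0$. Since $\CV$ is unramified, the product formula for epsilon factors \cite{Lau} gives $\epsilon(\CV)=1$.

Now $\cg_j$ is symplectic for odd $j$. For $z\in\tZ_1$ we therefore have $\det(z^\phi\mid E')=\prod_j\epsilon(\cg_j)^j=1$. As $\tZ_1$ generates $\tZ$, this proves (a).

For (b), apply the same computation to the $(-1)$-eigenspaces of $s$ in the $\cg_j$. It shows that the $(-1)$-eigenspace $E'_-$ of $s$ has even dimension, and that $\det(z^\phi\mid E'_-)=1$. In $SO(E')$ write $s=s_1s_2$, where $s_1$ is $-1$ on $E'_-$ and $1$ on its orthogonal complement. A lift of $s_1$ is a volume element of $E'_-$, so it is fixed by $z^\phi$. The element $s_2$ lies in a torus centralized by $z^\phi$, so its lifts are fixed by connectedness.
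\end{proof}

\sssec{}
Let $\tZ^\sharp\to\tZ$ be the pullback of the spin cover, and define $Z^\sharp$ and $K^\sharp$ likewise. A function or a representation is \emph{genuine} if the kernel acts on it by the sign character. Let $\CR_e$ be the space of genuine regular functions on $\tZ^\sharp_1$ that are invariant under conjugation.

By Lemma~\ref{l:spin}(b), the two lifts of an element of $K$ are never conjugate. So the conjugacy classes in $K^\sharp$ form a double cover of $\Psi_{\sigma,e}$. We let $\CS$ be the associated line bundle. For $e=0$ we have $E'=0$, and the cover is canonically split.

By the Peter--Weyl theorem, $\CR_e$ is a dense subspace of $L^2(\Psi_{\sigma,e},\mu;\CS)$.

\ssec{The Chern character}

\sssec{}
Let $t\in\BG_m$ act on $\fs$ by $t^{-2}$. Consider the $\tH$-invariant function $\Omega(y,x)=\frac12\omega(xy,y)$ on $E\times\fs$. Koszul duality is an equivalence $\kappa$ from $\IndCoh(\CY)$ to the category of $H\times\BG_m$-equivariant matrix factorizations of $\Omega$. It takes singular support to support; see \cite[Sect. 2.3]{To}.

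Explicitly, represent a coherent object $\CM$ by an $R$-module that is finite and projective over $\CO(E)$. Then
$$\kappa(\CM)=\Bigl(\CM\otimes\CO(\fs),\ d+\sum_ix_i\xi_i\Bigr),$$
where $\xi_i$ and $x_i$ are dual bases of $\fs$ and $\fs^*$. The element $-1\in\BG_m$ defines the $\BZ/2$-grading.

\sssec{}
Let $\BS$ be the $\BZ/2$-graded spinor module of $E'$. Clifford multiplication makes $S:=\BS\otimes\CO_{E'}$ a $\tZ^\sharp$-equivariant factorization of $Q$.

The stabilizer of $e$ in $H\times\BG_m$ has Levi factor $Z\times\BG_m$, where $t$ acts on $E'$ by $\phi(t)$. The weights of the cocharacter $t\mapsto t\phi(t)$ of $SO(E')$ have even multiplicities. So this cocharacter lifts to $\on{Spin}(E')$, and the lift makes $S$ graded.

By Kn\"orrer periodicity, every factorization $A$ of $Q$ on $E'$ is canonically $S\otimes\Hom(S,A)$, where Hom is non-equivariant. Hence the category $\bD_e$ of $Z\times\BG_m$-equivariant factorizations of $Q$ is semi-simple. Up to shift, its simple objects are the $S\otimes U$, with $U$ an irreducible genuine representation of $Z^\sharp$.

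Thus $\Tr(\Frob,\bD_e)$ has a basis indexed by the Frobenius-stable $U$. Taking characters identifies it with $\CR_e$.

\sssec{}
For a coherent Weil object $\CM$ on $\CY$, put
$$U_e(\CM):=\Hom(S,\kappa(\CM)|_{E'\times\{e\}}),\qquad\on{ch}_e(\CM)(z):=\tr(z,U_e(\CM)).$$
Here $U_e(\CM)$ is a finite-dimensional $\BZ/2$-graded genuine representation of $\tZ^\sharp$.

Restriction to $E'\times\{e\}$ is a functor $\bB_\Nilp\to\bD_e$ that preserves compactness. So it induces a linear map $\on{ch}_e:V_\sigma\to\CR_e$, which is given on classes by the formula above. For $v\in V_\sigma$ we define
\begin{equation}\label{e:hat}
\wh v|_{\Psi_{\sigma,e}}:=\frac{\on{ch}_e(v)}{\Delta(\fv)},
\end{equation}
and we let $\wh v$ be zero on the parts of $\Psi$ attached to other $\sigma$.

\begin{rem}
The fibers of $\kappa(\CM)$ at $(0,0)$ and $(0,e)$ have the same underlying graded space. Hence
$$\on{ch}_0(v)(z^\phi)=\tr(z,\BS)\cdot\on{ch}_e(v)(z).$$
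We have $|\tr(z,\BS)|^2=|\Delta(E')|$. On $K$ this vanishes only if $L(\frac12,\cg_j)=0$ for some odd $j$. Away from such zeros, the non-tempered values of $\wh v$ are therefore determined by analytic continuation of the tempered ones.
\end{rem}

\ssec{Proof of Theorem~\ref{t:main}(a)--(c)}

\sssec{}
By (R4), the $\sigma$-factor of $\Exc$ is spanned by the characters $a_W$ of representations $W$ of $\tH/c^\BZ$. The element $a_W$ takes the class of $\CM$ to that of $W\otimes\CM$. Since $U_e(W\otimes\CM)=W\otimes U_e(\CM)$, we obtain (a).

\sssec{}
For $Y=\{0\}$, the isomorphism \eqref{e:big} is multiplicative, so it preserves units. By \cite[Theorem 1.3.10]{GLR1}, the component of $\poinc$ in $V_\sigma$ is therefore the class of $\CO_\CY$. The factorization $\kappa(\CO_\CY)$ is supported on $x=0$, and its fiber at the origin has character $\Delta(\fs)$. This proves (b).

\sssec{}
Point (c) rests on the following computation. Its underlying isomorphism is a form of \cite[Theorem 0.4.3]{GLR2}.

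\begin{prop}\label{p:gr}
Let $Y'\subset Y$ be closed $\tH$-stable subsets of the nilpotent cone of $\fs$ that differ by one $\tH$-orbit. If this orbit is a single $H$-orbit $He$, then \eqref{e:hat} defines an isomorphism $\Tr(\Frob,\bB_Y/\bB_{Y'})\simeq\CR_e$. Otherwise the trace is zero.
\end{prop}

\begin{proof}
The quotient consists of factorizations on $E\times(\fs-Y')$ supported over the orbit. It is a direct sum over $H$-orbits, which Frobenius permutes transitively. This gives the last assertion. Assume now that $Y-Y'=He$.

Let $i$ be the embedding of $E\times He$, and let $\pi:E\to E/E^e\simeq E'$ be the projection. The unipotent radical of the stabilizer of $e$ acts orthogonally on $E/E^e$, and this action lifts to $\BS$. So we obtain a Frobenius-equivariant functor
$$\Phi:\bD_e\to\bB_Y/\bB_{Y'},\qquad S\otimes U\mapsto i_*(\pi^*S\otimes U).$$
It preserves compactness. Its image generates the target, for three reasons. Direct images along $i$ generate. The object $\pi^*S$ generates the non-equivariant factorizations of $Q$ on $E$. Finally, the irreducible representations of the stabilizer are those of its Levi factor.

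The functor $i^!i_*$ has a finite filtration whose terms are given by tensoring with $\Lambda^k\fv[-k]$. The non-equivariant endomorphisms of $\pi^*S$ are $\CO(E^e)$. Invariants for the stabilizer are computed by the cohomology of $\fu$. Hence, up to shifts, $\Hom(\Phi(S\otimes U),\Phi(S\otimes U'))$ is built from the spaces
$$\bigl(U^*\otimes U'\otimes\Sym^{k_1}(E^e)^*\otimes\Lambda^{k_2}\fv\otimes\Lambda^{k_3}\fu^*\bigr)^Z.$$
After squaring $c$, we can choose a central lift of it in $\tZ^\sharp$, and let it act trivially on all $U$. The term $k_1=k_2=k_3=0$ is then the image of the Hom in $\bD_e$, and all other terms are contracting.

Compute both traces by normalized twisted Hochschild complexes on these generators. The cone of $\Tr(\Phi)$ has an exhaustive filtration whose terms are sums of tensor products of the spaces above. Each product has at least one contracting factor, so $c-1$ is invertible on the cone. But $c$ acts as $\Frob^n$, and an automorphism acts as the identity on its own trace, by rotation of the Hochschild complex. So the cone is zero.

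Finally, $i^*i_*$ is filtered by tensoring with $\Lambda^k\fv^*[k]$. So $\on{ch}_e\circ\Tr(\Phi)$ is multiplication by $\Delta(\fv^*)$. The ratio $\Delta(\fv^*)/\Delta(\fv)=\pm\det(z^\phi\mid\fv)^{-1}$ is an invertible regular function.
\end{proof}

Categorical traces take localization sequences to fiber sequences. By induction, all $\Tr(\Frob,\bB_Y)$ lie in degree $0$ and embed into $V_\sigma$. The map $\on{ch}_e$ kills $\Tr(\Frob,\bB_Y)$ if $e\notin Y$. Removing one open orbit at a time, we obtain point (c) from the proposition. \qed

\section{The bilinear formula}\label{s:bilinear}

\ssec{The trace of Frobenius on Hom}\label{ss:loc}

\begin{prop}\label{p:loc}
For compact Weil objects $\CM_1,\CM_2$ of $\IndCoh_\Nilp(\CZ)$,
$$\tr(\Frob,\Hom(\CM_1,\CM_2))=\sum_e\int_K\on{ch}_e(\CM_1)(z^{-1})\,\on{ch}_e(\CM_2)(z)\,\frac{\Delta(\fu^*)}{\Delta(\fv^*)\,\Delta((E^e)^*)}\,dz.$$
The sum is over the $\tH$-stable nilpotent $H$-orbits.
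\end{prop}

\begin{proof}
The sheaf Hom from $\kappa(\CM_1)$ to $\kappa(\CM_2)$ is a $\BZ/2$-graded complex of vector bundles on $E\times\fs$. Its cohomology sheaves $\CG^\pm$ are coherent and $\tH$-equivariant. The spaces $\Gamma(\CG^\pm)^H$ are the even and odd parts of $\on{Ext}^\bullet(\CM_1,\CM_2)$. Factorizations are supported on the critical locus of $\Omega$, so $\CG^\pm$ are supported on
$$\{(y,x)\mid y\text{ lies in the null-cone},\ x\text{ is nilpotent},\ xy=0\}.$$

The only closed $H$-orbit in this set is the origin. Indeed, a point $(y,x)$ with closed orbit has a reductive stabilizer. The element $x$ is nilpotent and central in its Lie algebra, so $x=0$, and then $y=0$. Hence the $H$-isotypic components of $\Gamma(\CG^\pm)$ are finite-dimensional, and $c$ acts locally finitely.

Let $\CG$ be one of $\CG^\pm$, and filter $\Gamma(\CG)^H$ by local cohomology along the $\tH$-orbits in the nilpotent cone of $\fs$. The contribution of $E\times He$ has an exhaustive filtration by the order of the pole, with terms
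\begin{equation}\label{e:terms}
\on C^\bullet\bigl(\fu,\ \Gamma(E,\CG_e)\otimes\Sym^k\fv\otimes\det\fv\bigr)^Z[-\dim\fv],\qquad k\geq0.
\end{equation}
Here $\CG_e$ is the derived restriction to $E\times\{e\}$. It is supported on $E^e$, so its cohomology is finitely generated over $\Sym(E^e)^*$.

The spaces $(E^e)^*$ and $\fv$ are contracting. So, already before taking $Z$-invariants, the sum of the terms \eqref{e:terms} has finite-dimensional generalized eigenspaces for $c^\phi$. The series of eigenvalues is dominated by a product of geometric series, uniformly on $K$. We may therefore compute traces term by term. The same bounds apply to $H$-orbits that are not $\tH$-stable. Frobenius permutes these without fixed points, so they contribute zero.

The trace of Frobenius on $Z$-invariants is the integral of the character over $K$. Also,
$$(-1)^{\dim\fv}\det(z^\phi\mid\fv)\sum_k\tr(z^\phi,\Sym^k\fv)=\Delta(\fv^*)^{-1}.$$
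So the contribution of $He$ is
$$\int_K\tr(z^\phi,\Gamma(E,\CG_e))\,\frac{\Delta(\fu^*)}{\Delta(\fv^*)}\,dz.$$
The Koszul resolution of $E'\subset E$ gives
$$\tr(z^\phi,\Gamma(E,\CG_e))=\tr(z^\phi,\Gamma(E',\CG_e|_{E'}))\cdot\Delta((E^e)^*)^{-1}.$$

Now take the difference of these expressions for $\CG^+$ and $\CG^-$. Since $E\times\fs$ is smooth, the spectral sequence for derived restriction converges. So the difference of the traces on the right is the trace on the Hom between the two factorizations restricted to $E'\times\{e\}$. This Hom is $U_e(\CM_1)^*\otimes U_e(\CM_2)$.
\end{proof}

\ssec{Automorphic duality and Serre duality}

\sssec{}\label{sss:tau}
Let $\tau$ be the pinned Chevalley involution of $G$, composed with conjugation by $\rho(-1)\in T_{\on{ad}}$. It is an involution defined over $\BF_q$. It acts on $\Bun_{N,\rho(\omega_X)}$, and $\chi\circ\tau=-\chi$. Put
$$\sB(\CF_1,\CF_2):=\on C_c(\Bun_G,\tau^*\CF_1\otimes\CF_2),\qquad\beta(v,w):=\sum_b\frac{v(\tau b)\,w(b)}{|\Aut(b)|}.$$
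For compact Weil objects, the trace formula gives $\tr(\Frob,\sB(\CF_1,\CF_2))=\beta(\sff(\CF_1),\sff(\CF_2))$.

Interchanging the two bundles in the Hecke stack acts on the Satake category by the Chevalley involution, and so does $\tau$. Hence the Hecke functors, with any number of moving points, are their own transposes for $\sB$. This is compatible with convolution, fusion and Frobenius.

It follows that $\sP$ is its own transpose (compare \cite[Sect. 1.6]{GLR1}). The spectral action is determined by the Hecke functors \cite[Theorem 8.1.4]{AGKRRV1}. So, by (R3), $\sB$ defines a $\QCoh(\LS)$-linear self-duality of $\bC$. In particular, distinct $\bC_\sigma$ are orthogonal.

\sssec{}
For coherent $\CM$ put $\CM^\vee:=\mathcal Hom(\CM,\CO_\CY)$. Up to a shifted line bundle this is Serre duality. It preserves singular support \cite[Sect. 4.7]{AG}, so it defines a second $\QCoh(\CZ)$-linear self-duality of $\IndCoh_\Nilp(\CZ)$.

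\begin{prop}\label{p:dual}
There is a shifted character $\CL_\sigma=\lambda[k]$ of $\tH$ and a Frobenius-equivariant isomorphism
$$\sB(\CF_1,\CF_2)\simeq\Hom(\BL(\CF_1)^\vee,\CL_\sigma\otimes\BL(\CF_2)),$$
functorial in $\CF_1,\CF_2\in\bC_\sigma$ with $\CF_1$ compact.
\end{prop}

\begin{proof}
The two dualities differ by a Frobenius-equivariant $\QCoh(\CZ)$-linear automorphism $\Theta$ of $\IndCoh_\Nilp(\CZ)$.

A compact object $\CM$ is perfect if and only if its singular support is zero. This holds if and only if $\on{Ext}^i(\CM,W\otimes\CM)=0$ for $i\gg0$, uniformly in the representation $W$ of $H$. The functor $\Theta$ preserves this condition. So it restricts to a linear automorphism of $\Xi(\QCoh(\CZ))$, which must be tensoring with an invertible object $\CL_\sigma$. By Proposition~\ref{p:model}(b), this object is a shifted character of $\tH$.

The automorphism $\Theta':=\CL_\sigma^{-1}\otimes\Theta$ satisfies $\Theta'\circ\Xi\simeq\Xi$. Hence $\Xi^R\circ\Theta'\simeq\Xi^R$, where $\Xi^R$ is the right adjoint. Since $\Xi^R$ is fully faithful on compact objects, $\Theta'\simeq\on{Id}$. These isomorphisms are canonical, so they commute with Frobenius.
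\end{proof}

\sssec{}
Put $|\CL_\sigma|:=|\lambda(c)|^{1/n}$. For every $e$, this is the absolute value of $\lambda(z^\phi)=\lambda(z)$ for $z\in K$.

\begin{cor}\label{c:bil}
There is a continuous function $\theta$ on $\Psi$ such that
$$\beta(v,w)=\int_\Psi\theta\,\wh v\,\wh w\,d\mu\qquad\text{for all }v,w\in V.$$
On $\Psi_{\sigma,e}$ we have $|\theta|=|\CL_\sigma|\,q^{d_G-d_N}$. On $\Psi_{\sigma,0}$, the function $\theta$ is a constant multiple of $\lambda(z)$.
\end{cor}

\begin{proof}
We have $\CM^\vee=\Hom_{\CO(E)}(\CM,\CO(E))\otimes\det\fs[\dim\fs]$. So $\kappa(\CM^\vee)$ is the transpose of $\kappa(\CM)$, twisted by $\det\fs$ and shifted.

The transpose of $S$ is $S$ up to parity, equivariantly for $\on{Spin}(E')$. Indeed, the anti-involution of the Clifford algebra that fixes $E'$ restricts to inversion on $\on{Spin}(E')$. Hence
$$\on{ch}_e(\CM^\vee)(z^{-1})=\pm\det(z^\phi\mid\fs)^{-1}\on{ch}_e(\CM)(z),$$
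with a sign that depends only on $(\sigma,e)$.

By (R2), it suffices to treat classes $v,w\in V_\sigma$ of compact Weil objects. Propositions \ref{p:loc} and \ref{p:dual}, together with \eqref{e:L} and \eqref{e:hat}, give
$$\beta(v,w)=\sum_e\pm\int_K\lambda(z)\,\frac{\det(z^\phi\mid\fv)}{\det(z^\phi\mid\fs)}\,\wh v\,\wh w\,\frac{dz}{L^\flat}.$$
For $e=0$ the ratio of determinants is $1$. In general, put $h_j=\dim H^0(X,\cg_j)$. The absolute value of the ratio is $q$ raised to the power
$$\sum_j(j+1)h_j-\sum_j(1+\tfrac j2)h_j=\tfrac12\sum_jjh_j=\tfrac12\dim(He).$$
Comparing with \eqref{e:mu}, we obtain the corollary.
\end{proof}

\section{From the bilinear form to the inner product}\label{s:herm}

\ssec{Adjoints of excursion operators}

\sssec{}
Let $a\mapsto a^*$ be the anti-linear involution of $\Exc$ that is complex conjugation on the Zariski-dense set $\Psi_{\{0\}}$. For a representation $W$ of $\tH/c^\BZ$ we have $a_W^*=a_{W^*}$.

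\begin{lem}\label{l:dense}
We have $a^*(\psi)=\ol{a(\psi)}$ for all $\psi\in\Psi$. The image of $\Exc$ is dense in the algebra of continuous functions on $\Psi$.
\end{lem}

\begin{proof}
The elements $\phi(q^{\pm1/2})$ are conjugate in $\phi(SL_2)$. So
$$\tr((z^\phi)^{-1},W)=\tr(z^{-1}\phi(q^{1/2}),W)=\ol{\tr(z^\phi,W)}.$$

By the Stone--Weierstrass theorem, it remains to see that $\Exc$ separates the points of $\Psi$. By (R4), the values $a(\psi)$ determine $\sigma$ and the conjugacy class of the semi-simple element $z^\phi$. Its polar decomposition in $\tH/c^\BZ$ recovers $z$ and $\phi(q^{1/2})$. Finally, two homomorphisms from $SL_2$ to the reductive group $Z_H(z)$ that agree on the diagonal torus are conjugate.
\end{proof}

\begin{prop}\label{p:normal}
For $a\in\Exc$ and $v,w\in V$ we have $(av,w)=(v,a^*w)$.
\end{prop}

\begin{proof}
We may take $a=a_W$, extended by zero to the other $\sigma$. Let $\sT_W$ be the endofunctor of $\bC$ that is $W\otimes-$ on $\bC_\sigma$ and zero on the other summands. Its right adjoint is $\sT_{W^*}$.

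We claim that $\sT_W$ preserves constructibility, has bounded propagation, and preserves purity and weights. This can be checked over an extension of $\BF_q$. So we may assume that $c$ has degree one, that $W$ is irreducible for $H$, and that $X_0$ has a rational point $x_0$.

Choose a representation $W'$ of $\cG$ whose restriction to $H$ contains $W$, and an eigenvector of $c$ in $\Hom_H(W,W'_{\sigma,x_0})$. Its eigenvalue has absolute value $1$. By Proposition~\ref{p:model}(b), we get a Frobenius-equivariant map from a weight $0$ twist of $\sT_W$ to the Hecke functor of $W'$ at $x_0$. This map is split once Frobenius is forgotten. Hecke functors have the three properties, so $\sT_W$ has them too.

Fix a compact Weil object $\CG\in\bC$. By (R2), it suffices to prove
\begin{equation}\label{e:adj}
(\sff(\sT_W\CG),\sff(\CF))=(\sff(\CG),\sff(\sT_{W^*}\CF))
\end{equation}
for every constructible Weil object $\CF\in\bC$, compact or not.

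Both sides are additive in $\CF$. They vanish if $\CF$ is zero on a certain quasi-compact open substack, which depends only on $\CG$ and $W$. Weil sheaves are mixed \cite[Corollaire VII.8]{LLaf}, and $\bC$ is stable under perverse truncations and subquotients. The perverse and weight filtrations are finite on the given open substack. So we may assume that $\CF$ is pure, of weight $r$.

For such $\CF$, Gabber's theorem \cite{Fu} gives $\ol{\sff(\CF)}=q^r\sff(\BD\CF)$, where $\BD$ is Verdier duality. By the trace formula,
$$(\sff(\CG),\sff(\CF))=q^r\tr(\Frob,\on C_c(\Bun_G,\CG\otimes\BD\CF))=q^r\tr(\Frob,\Hom(\CG,\CF)^*)$$
for every compact Weil object $\CG$. The object $\sT_{W^*}\CF$ is also pure of weight $r$. So \eqref{e:adj} follows from $\Hom(\sT_W\CG,\CF)\simeq\Hom(\CG,\sT_{W^*}\CF)$.
\end{proof}

\ssec{Positivity}

\begin{prop}\label{p:pos}
For $v\in V$ we have $(v,v)=\int_\Psi|\theta|\,|\wh v|^2\,d\mu$. For every $\sigma$, the character $\lambda$ is trivial on $H$.
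\end{prop}

\begin{proof}
Put $Jv:=\tau^*\ol v$. This is an involution, and $(v,w)=\beta(Jw,v)$. By Corollary~\ref{c:bil} and Lemma~\ref{l:dense},
$$(av,w)=\int a\,\theta\,\wh v\,\wh{Jw}\,d\mu,\qquad\ol{(a^*w,v)}=\int a\,\ol{\theta\,\wh w\,\wh{Jv}}\,d\mu.$$
These are equal by Proposition~\ref{p:normal}. The functions $a$ are dense and $\mu$ has full support, so
$$\theta\,\wh v\,\wh{Jw}=\ol{\theta\,\wh w\,\wh{Jv}}$$
at every point. Taking $w=Jv$ gives $|\wh{Jv}|=|\wh v|$.

Next, for every $a$,
$$0\leq(av,av)=(a^*av,v)=\int|a|^2\,\theta\,\wh v\,\wh{Jv}\,d\mu.$$
So the function $\theta\,\wh v\,\wh{Jv}$ is non-negative. It therefore equals its absolute value, which is $|\theta|\,|\wh v|^2$. This proves the first assertion.

Since $\chi\circ\tau=-\chi$, we have $J(\poinc)=\poinc$. Taking $v=\poinc$, we find that $\theta>0$ on $\Psi_{\sigma,0}$. So $\lambda$ is constant on a coset of a maximal compact subgroup of $H$, and hence trivial on $H$.
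\end{proof}

\ssec{Proof of Theorem~\ref{t:main}(d)}

\sssec{}
Thus $\CL_\sigma$ is a one-dimensional complex with an action of Frobenius, and $|\CL_\sigma|$ is the absolute value of the eigenvalue. In Sect.~\ref{s:whit} we prove:

\begin{thm}\label{t:const}
For every Frobenius-stable $\sigma$ we have $|\CL_\sigma|=q^{d_N-d_G}$.
\end{thm}

\sssec{}
Granting this, $|\theta|=1$, and $v\mapsto\wh v$ is an isometry by Proposition~\ref{p:pos}.

It remains to find the closures. Let $Y=Y'\sqcup He$ be as in Proposition~\ref{p:gr}. Assume by induction that the closure of the image of $\Tr(\Frob,\bB_{Y'})$ consists of all $L^2$-sections over the orbits in $Y'$. Modulo these sections, the image of $\Tr(\Frob,\bB_Y)$ is $\CR_e$, which is dense in $L^2(\Psi_{\sigma,e},\mu;\CS)$. So the same assertion holds for $Y$. Summing over $\sigma$ gives point (d). \qed

\section{The two Whittaker functionals}\label{s:whit}

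This section contains the proof of Theorem~\ref{t:const}. Extending $\BF_q$ replaces the Frobenius on $\CL_\sigma$ by a power, so we may extend the ground field freely.

\ssec{A reformulation}

\sssec{}
Consider the functors
\begin{align*}
\sW_!(\CF)&:=\on C_c(\Bun_{N,\rho(\omega_X)},\fp^*\CF\otimes\chi^*\AS^{-1})=\sB(\Poinc,\CF),\\
\sW_*(\CF)&:=\on C(\Bun_{N,\rho(\omega_X)},\fp^!\CF\otimes\chi^*\AS^{-1})=\Hom(\Poinc,\CF).
\end{align*}

\begin{lem}\label{l:W}
On $\bC_\sigma$ there is a Frobenius-equivariant isomorphism $\sW_!\simeq\CL_\sigma\otimes\sW_*$.
\end{lem}

\begin{proof}
Since $\sP$ is its own transpose, $\sW_!(\CF)=\sB(\sP(\Poinc),\CF)$. By (R1), the $\sigma$-component of $\sP(\Poinc)$ corresponds to $\Xi(\CO_\CZ)$. This is the local cohomology of $\CO_\CY$ along the null-cone. Under the duality $\CM\mapsto\CM^\vee$, pairing with it is the functor of global sections. Now apply Proposition~\ref{p:dual}, extended by continuity, and (R1).
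\end{proof}

So it suffices to compare $\sW_!(\CF)$ and $\sW_*(\CF)$ for one Weil object $\CF\in\bC_\sigma$ on which they are finite-dimensional and non-zero.

\ssec{The irreducible case}\label{ss:irred}

\sssec{}
Let $G$ be semi-simple and let $\sigma$ be irreducible. Then $H$ is finite, $\CY=E/H$, and $\dim E=2d_G$. Let $\CF$ correspond to the skyscraper $\delta$ at the origin, with the trivial action of $\tH$. Then $\sW_*(\CF)=\BC$.

\sssec{}
We claim that $\Hom(\CF,\Eis_!\CG)=0$ for every proper parabolic and every sheaf $\CG$.

By Proposition~\ref{p:dual}, we have $\Hom(\CF,-)\simeq\sB(\CF',-)$ on $\bC$, where $\CF'$ also corresponds to a shifted skyscraper. Both functors factor through $\sP$, so they agree on all of $\Shv(\Bun_G)$. By the projection formula, it suffices to show that the constant terms $\CT_!(\CF')$ vanish.

This is the sheaf version of \cite[Proposition 8.23]{VLaf}. The Hecke transforms of $\CF'$ at a point are sums of copies of finitely many compact objects. So they are all extended by zero from one quasi-compact open substack. Hence the degrees of the Levi bundles on which their constant terms are non-zero have a common upper bound.

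On the other hand, the constant term of a Hecke transform of $\CF'$ is filtered by Hecke transforms of $\CT_!(\CF')$ for the Levi. Take as highest weight a large strictly dominant central cocharacter of the Levi. The term that raises the degree most is then a translation. If $\CT_!(\CF')\neq0$, this violates the bound.

\sssec{}
By the claim and (R5), $\Hom(\CF,\Poinc)\simeq\Hom(\CF,\fp_*\chi^*\AS)$. Verdier duality and (R1) now give
\begin{align*}
\sW_!(\CF)^*&\simeq\Hom(\CF,\fp_*\chi^*\AS)[2d_N](d_N)\simeq\Hom(\CF,\sP(\Poinc))[2d_N](d_N)\\
&\simeq\Hom_\CY(\delta,\CO_\CY)[2d_N](d_N)\simeq\det E\,[2d_N-2d_G](d_N).
\end{align*}
Here $H$ acts trivially on $\det E$, because it preserves $\omega$. Frobenius acts on the last line with absolute value $q^{d_G-d_N}$. Hence $|\CL_\sigma|=q^{d_N-d_G}$.

\ssec{Adding a center}\label{ss:center}

Let $G$ be reductive and let $\sigma$ be irreducible. Put $G'=[G,G]$. The map $r:\Bun_{G'}\to\Bun_G$ is the base change of $\pt\to\Bun_{G/G'}$ along the smooth map $\Bun_G\to\Bun_{G/G'}$.

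A non-zero covector pulled back from $\Bun_{G/G'}$ is central, so it is not nilpotent. Hence the compact objects $\CF\in\bC$ are locally acyclic over $\Bun_{G/G'}$, and
$$r^!\CF\simeq r^*\CF[-2d](-d),\qquad d=d_G-d_{G'}.$$

The functor $r^*$ commutes with the Hecke functors of $G'$. So it takes $\bC_\sigma$ to the summand for $G'$ indexed by the image of $\sigma$, which is again irreducible. Also, $\sW_!=\sW_!^{G'}\circ r^*$ and $\sW_*=\sW_*^{G'}\circ r^!$. By Sect.~\ref{ss:irred},
$$|\CL_\sigma|=q^{d_N-d_{G'}}\cdot q^{-d}=q^{d_N-d_G}.$$

\ssec{The general case}

\sssec{}
Let $\sigma$ be arbitrary. It is induced from an irreducible local system $\sigma_M$ for a standard Levi subgroup $\cM$. Over $\BF_{q^n}$, the element $c$ is a Weil structure on $\sigma_M$. Let $P^-=MU^-$ be the opposite parabolic, with projection $\fq:\Bun_{P^-}\to\Bun_M$.

Define $\sW^M_!$ and $\sW^M_*$ using $\Bun_{N_M,\rho(\omega_X)}$. They differ from the standard functors for $M$ by translation by a central torsor. This translation is a composition of Hecke functors, so Sect.~\ref{ss:center} applies to them.

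Choose a compact Weil object $\CF_M$ in the summand of $\sigma_M$ such that $\sW^M_*(\CF_M)\neq0$. It exists by (R1). We may assume that it is supported on the component of $\Bun_M$ containing $\rho(\omega_X)$. Let $d$ be the relative dimension of the smooth map $\fq$ over this component. Put $\CF:=\Eis_!(\CF_M)$, the $!$-direct image of $\fq^*\CF_M$ to $\Bun_G$. By (R5), $\CF\in\bC_\sigma$.

\begin{lem}
We have $\sW_!(\CF)\simeq\sW^M_!(\CF_M)$ and $\sW_*(\CF)\simeq\sW^M_*(\CF_M)[-2d](-d)$, compatibly with Frobenius.
\end{lem}

\begin{proof}
This is the degree zero case of the usual unfolding; compare \cite[Sect. 9]{GR}. Let $j:\Bun_{P^-}\to\wt\Bun_{P^-}$ be Drinfeld's compactification in the given degree. It is proper over $\Bun_G$. By base change, both functors are computed on
$$\Bun_{N,\rho(\omega_X)}\times_{\Bun_G}\wt\Bun_{P^-}.$$
For $\sW_!$ we take the compactly supported cohomology of the $*$-pullback of $j_!\fq^*\CF_M$. For $\sW_*$ we take the cohomology of its $!$-pullback. Both are twisted by $\chi^*\AS^{-1}$.

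Stratify by the relative position $w\in W/W_M$ of the two reductions at the generic point of $X$. If $w\neq1$, the group $N\cap wU^-w^{-1}$ contains a simple root subgroup. Re-glue by this group at a point of $X$ where the reductions are non-degenerate and in position $w$. This preserves the $M$-bundle, and both pullbacks are equivariant for it. It changes $\chi$ by a non-trivial character. So the stratum contributes to neither functor.

On the open stratum, the Pl\"ucker coordinates that measure transversality are non-zero sections of line bundles of degree $0$. So they vanish nowhere. The open stratum is therefore $\Bun_{N_M,\rho(\omega_X)}$, it maps to $\Bun_{P^-}$, and $\chi$ restricts to the function $\chi$ for $M$. The lemma follows, since $\fq^*=\fq^![-2d](-d)$.
\end{proof}

\sssec{}
The lemma and Sect.~\ref{ss:center} give $|\CL_\sigma|=q^{d_{N_M}-d_M-d}$. Let $d^+$ be the analog of $d$ for the standard parabolic. Computing dimensions as Euler characteristics at $\rho(\omega_X)$, we find
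$$d_G=d_M+d+d^+,\qquad d_N=d_{N_M}+d^+.$$
Hence $d_{N_M}-d_M-d=d_N-d_G$. This proves Theorem~\ref{t:const}, and with it Theorem~\ref{t:main}. \qed

\section{Proof of the corollaries}\label{s:cor}

\ssec{The atoms of the measure}\label{ss:atoms}

A conjugacy class in $K$ is a compact submanifold. It has positive measure if and only if it is a union of connected components, that is, if and only if $\Aut(\psi)$ is finite.

In this case the orbit map $k\mapsto kzk^{-1}$, from the compact form of $Z$ onto the class, has degree $|\Aut(\psi)|$. Its Jacobian is
$$\det(1-z\mid\on{Lie}Z)=\det(1-q^{-1}z\mid H^2(X,\cg_0))=L^\flat(\psi)/L(\psi).$$
Hence
\begin{equation}\label{e:atom}
\mu(\{\psi\})=\frac{q^{\,d_N-d_G+\frac12\dim(H_\sigma\cdot e)}}{|\Aut(\psi)|\cdot L(\psi)}.
\end{equation}
A section of $\CS$ supported at such a $\psi$ is locally constant on $K^\sharp$, so it belongs to $\CR_e$.

\ssec{Proof of Corollary~\ref{c:LM}}

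Point (a) follows from points (a), (b) and (d) of Theorem~\ref{t:main}.

Let $G$ be semi-simple and let $(\sigma,z)$ be irreducible. Then $(\sigma,z)$ is semi-simple, has a finite automorphism group, and is pure of weight $0$ \cite[Proposition 25.4.6]{AGKRRV1}. So it defines an atom $\psi\in\Psi_{\{0\}}$.

By Lemma~\ref{l:dense}, the eigenspace is spanned by the element $f$ whose transform is the indicator function of $\psi$. This function lies in $\CR_0$, so $f\in V_{\{0\}}$ by Proposition~\ref{p:gr}. Being compactly supported and Hecke-finite, $f$ is cuspidal \cite[Proposition 8.23]{VLaf}. Finally, $(f,\poinc)=(f,f)=\mu(\{\psi\})$, and we apply \eqref{e:atom}. \qed

\ssec{Proof of Corollary~\ref{c:Arthur}}

The Satake parameter of $\psi$ at $x$ is the product of $\phi(q_x^{1/2})$ and the Frobenius of $(\sigma,z)$ at $x$. The latter commutes with $\phi$, and its eigenvalues have absolute value $1$. This gives (a). Point (b) follows from points (c) and (d) of Theorem~\ref{t:main}.

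If $e'$ lies in the boundary of $He$, then $\on{ad}(e')$ has smaller rank than $\on{ad}(e)$ on $\fh$, and hence on $\cg$. So no $H$-orbit in $\bO\cap\fh$ lies in the closure of another. By Proposition~\ref{p:gr}, $V_{\ol\bO}/V_{\ol\bO-\bO}$ is therefore the direct sum of the $\CR_e$, over all $(\sigma,e)$ with $e\in\bO$.

By (R4) and Lemma~\ref{l:dense}, the map from $\Psi$ to Satake parameters at a given place has finite fibers. So a Hecke-finite element of $L^2_\bO$ is supported on finitely many points, and hence on atoms. By Sect.~\ref{ss:atoms}, such an element lies in $\bigoplus\CR_e$. This proves (c). \qed

\appendix

\section{Proof of Proposition~\ref{p:model}}\label{s:app}

We follow the strategy of \cite[Sect. 3]{OpR}.

\ssec{The completion at the closed point}

\sssec{}\label{sss:rigid}
Let $\CZ^\wedge$ be the completion of $\CZ$ along its closed point $\pt/H$. The tangent complex there is $\on C(X,\cg_\sigma)[1]$. So the structure sheaf of $\CZ^\wedge$ has a complete filtration with terms $\Sym^k(E^*\oplus\fs[1])$. For $k>0$ these have negative weights.

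On the $H$-invariants of a complex of negative weights, $\Frob-1$ is invertible. Hence an equivariant lifting problem along this filtration, with coefficients of weight $0$, has a contractible space of solutions. The same holds for powers of Frobenius.

\sssec{}
In particular, the tautological $H$-torsor on $\pt/H$ extends equivariantly to $\CZ^\wedge$. So $\CZ^\wedge=\on{Spf}(\wh R)/H$, where $\wh R$ is a complete local algebra with an action of $\tH$.

Decompose the finite stages of $\wh R$ by weights. The part of weight $-1$ is $E^*$. The part of weight $-2$ is the cone of the map $\fs\to\Sym^2E^*$ dual to the first obstruction map, which is $y\mapsto\frac12[y,y]$. These two parts define an equivariant homomorphism $R\to\wh R$. It is an isomorphism on cotangent complexes at the origin, and hence on completions.

\ssec{Passing to the whole component}

\sssec{}
By \cite[Theorem 5.4.2]{AGKRRV1}, $\CZ$ is relatively algebraic over its coarse moduli space, which is a formal affine scheme with one point. Thus $\CZ$ is a colimit of stages cut out by Koszul complexes on powers of invariant functions. Each stage is the quotient of an affine derived scheme, almost of finite type, by a reductive group, and its classical ring of invariants is Artinian and local. The completion of $\CY$ along the null-cone has the same description.

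On such a stage, every isotypic component of a coherent module is finite-dimensional. Let $I$ be the ideal of the closed orbit. The intersection of the submodules generated by the powers of $I$ vanishes near that orbit, by Krull's theorem. It vanishes everywhere, since its support is closed and invariant. So completion along the closed orbit does not change the isotypic components.

Apply this to the cohomology of the coordinate ring. We find that the ring is the limit of its $I$-adic approximations, taken in equivariant algebras. Consequently, maps from a stage to the quotient of an affine scheme by a reductive group are the same as maps from its completion. This is the coherent completeness of \cite{AHR}.

A map from a completed stage to either formal stack factors through a stage, because the invariant functions that vanish at the closed point become nilpotent. So the isomorphism of completions and its inverse extend uniquely. By uniqueness, the extensions are mutually inverse and Frobenius-equivariant.

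\sssec{}
For (b), note that the endomorphisms of a pure fiber have weight $0$. By Sect.~\ref{sss:rigid}, the identity of the fiber lifts to an equivariant isomorphism. In the same way, the $\cG$-torsor given by evaluation at a point of $X$ is induced from the $H$-torsor, equivariantly for a power of Frobenius.

For (a), the two singular support conditions are defined by two maps from the vector bundle $\cg^*(-1)$ to the first cohomology of the tangent complex. One comes from evaluation at the point, and the other from the projection $\cg^*(-1)\to\fs^*$. Both commute with a power of Frobenius, and they agree at $\sigma$. The source is generated in weight $2$. The target is a quotient of $\CO\otimes\fs^*$, so its sections that vanish at $\sigma$ have weights $<2$. Hence the two maps are equal. \qed

\begin{thebibliography}{AGKRRV3}

\bibitem[AG]{AG} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

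\bibitem[AGKRRV1]{AGKRRV1} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[AGKRRV2]{AGKRRV2} The same authors, \emph{Duality for automorphic sheaves with nilpotent singular support}, arXiv:2012.07665.

\bibitem[AGKRRV3]{AGKRRV3} The same authors, \emph{Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.

\bibitem[AHR]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[BZSV]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[FR]{FR} J.~F{\ae}rgeman and S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

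\bibitem[Fu]{Fu} K.~Fujiwara, \emph{Independence of $\ell$ for intersection cohomology (after Gabber)}, in Algebraic Geometry 2000, Azumino, Adv. Stud. Pure Math. 36 (2002).

\bibitem[GaLiRe]{GaLiRe} D.~Gaitsgory, K.~Lin and W.~Reeves, \emph{On the excursion algebra}, arXiv:2602.11343.

\bibitem[GLR1]{GLR1} D.~Gaitsgory, V.~Lafforgue and S.~Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

\bibitem[GLR2]{GLR2} D.~Gaitsgory, V.~Lafforgue and S.~Raskin, \emph{The unramified Arthur--Ramanujan conjecture}, arXiv:2612.29494.

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[KO]{KO} D.~Kazhdan and A.~Okounkov, \emph{On the unramified Eisenstein spectrum}, arXiv:2203.03486.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

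\bibitem[Lin]{Lin} K.~Lin, \emph{Poincar\'e series and miraculous duality}, preprint (2022).

\bibitem[LLaf]{LLaf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[LM]{LM} E.~Lapid and Z.~Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, arXiv:1309.3190.

\bibitem[NT]{NT} D.~Nadler and J.~Taylor, \emph{The Whittaker functional is a shifted microstalk}, preprint (2022).

\bibitem[OpGL]{OpGL} OpenAI, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint (September 2026), github.com/openai/math.

\bibitem[OpR]{OpR} OpenAI, \emph{Rationality of the canonical unramified Arthur filtration}, preprint (September 2026), github.com/openai/math.

\bibitem[To]{To} Y.~Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, arXiv:1907.09076.

\bibitem[VLaf]{VLaf} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

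\end{thebibliography}

\end{document}
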